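\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\an}{\operatorname{An}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title{Energy Conditions and Positive Mass for Non-Differentiable Spacetimes}
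\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Lorentzian counterpart of Gromov's theorem on limits of scalar curvature lower bounds. If smooth spacetime metrics satisfying the dominant energy condition converge in $C^\alpha$, for some $\alpha>0$, to a $C^2$ metric, then the limit satisfies the dominant energy condition. The same holds for the weak and strong energy conditions. We assume no derivative bound, symmetry, or gauge condition. The Einstein tensors are automatically bounded in $L^1_{\rm loc}$, and the stress-energy gained in the limit is pointwise a sum of null dusts. We then define the energy $E$ and momentum $P$ of a continuous Lorentzian metric that is asymptotically flat in a H\"older sense. For spin spacetimes of any dimension $n+1\ge4$ that satisfy the dominant energy condition in the sense of approximations, we prove $E\ge|P|$.
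\end{abstract}

\maketitle

\section{Introduction}

A lower bound for the scalar curvature of a Riemannian metric survives uniform convergence. This theorem of Gromov \cite{Gromov}, reproved by Bamler \cite{Bamler} with Ricci flow, has led to a theory of scalar curvature for metrics without derivatives. Burkhardt-Guim \cite{BG19,BG24} introduced curvature bounds and an ADM mass for continuous metrics. Mazurowski and Yao \cite{MY} then proved a positive mass theorem, with rigidity, for continuous metrics on $\R^3$ that are locally uniform limits of metrics with almost non-negative scalar curvature.

In general relativity, these are statements about time symmetric slices. The underlying object is a Lorentzian metric $g$, the curvature hypothesis is the dominant energy condition on the Einstein tensor $G(g)=\Ric-\frac12Rg$, and the positive mass theorem is the inequality $E\ge|P|$ \cite{SY,Witten}. Removing derivatives from this setting raises new difficulties. A perturbation of $g$ that is small in $C^\alpha$ can change the second fundamental form of a slice by an arbitrary amount, so the induced initial data need not converge. Moreover, the Einstein equations are hyperbolic, and gravitational waves of arbitrarily small amplitude can carry a definite amount of energy.

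We show that H\"older control, with any positive exponent, is nevertheless enough. Throughout, $n\ge3$ and $0<\alpha<1$.

\begin{theorem}\label{thm-closure}
Let $g_m$ be smooth Lorentzian metrics on a manifold $M^{n+1}$ that converge in $C^\alpha_{\rm loc}$ to a $C^2$ Lorentzian metric $g$, and let $\Lambda\in\R$. If every $G(g_m)+\Lambda g_m$ satisfies the dominant energy condition, then so does $G(g)+\Lambda g$. The same is true for the weak energy condition and for the strong energy condition.
\end{theorem}

It is therefore consistent to say that a rough metric satisfies the dominant energy condition if it is a limit of smooth metrics that do. Our second result is a positive mass theorem for such metrics. They need only be continuous on a compact set, and near infinity they converge to the Minkowski metric in $C^\alpha$ at the usual rate $\tau>\frac{n-2}2$. Averaging the ADM integrals over space and time gives quantities $E_r$ and $P_r$ that contain no derivatives of the metric. Definitions \ref{def-af}--\ref{def-mass} make this precise.

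\begin{theorem}\label{thm-pmt}
Let $(M^{n+1},g)$ be a continuous asymptotically flat spin spacetime that satisfies the dominant energy condition in the sense of approximations. Then $E=\lim_{r\to\infty}E_r$ exists in $[0,\infty]$. If $E$ is finite, then $P=\lim_{r\to\infty}P_r$ exists and
\[
E\ge|P|.
\]
The limits do not depend on the cutoff functions used to average.
\end{theorem}

\begin{rem}
Every orientable three-manifold is spin, so in dimension $3+1$ the theorem covers all orientable topologies. It does not contain the theorem of \cite{MY}: we need H\"older control near infinity, our approximating metrics satisfy the energy condition exactly, and we do not treat the case of equality. We do not know whether Theorem \ref{thm-closure} holds for $\alpha=0$.
\end{rem}

The Einstein tensor is not continuous under H\"older convergence. The discrepancy is called \emph{backreaction}, and we can describe it.

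\begin{theorem}\label{thm-radiation}
In each case of Theorem \ref{thm-closure}, the tensors $G(g_m)$ are bounded in $L^1_{\rm loc}$. Every weak limit point $T$ of this sequence, in the sense of measures, is a locally bounded tensor field. At almost every point, $G(g)-T$ is a finite sum of tensors $\zeta\otimes\zeta$ with $\zeta$ null. In particular, $G(g)-T$ is trace-free and positive semidefinite.
\end{theorem}

This applies to a conjecture of Burnett \cite{Burnett}, which says that a uniform limit of vacuum metrics with bounded first derivatives solves the Einstein--massless Vlasov system. The conjecture has a pointwise part, which prescribes the form of the Einstein tensor, and a dynamical part, which is a transport equation along null geodesics. We obtain the pointwise part without the derivative bound. We make no claim about the dynamical part.

\begin{corollary}\label{cor-vacuum}
If a $C^2$ Lorentzian metric $g$ is a $C^\alpha_{\rm loc}$ limit of smooth Ricci flat metrics, then its scalar curvature vanishes, and at every point $\Ric(g)$ is a finite sum of tensors $\zeta\otimes\zeta$ with $\zeta$ null.
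\end{corollary}

\subsection{Discussion}
Three bodies of work lie close to ours. The first is the Riemannian theory of continuous metrics. Since \cite{MY}, Burkhardt-Guim \cite{BG26} has proved positivity of the mass for small continuous perturbations of $\R^n$. Related rigidity, distributional, and isoperimetric results appear in \cite{CLW,GH,FGP}. We take the notion of a curvature condition in the sense of approximations from \cite{MY}. Averaging the ADM integral to remove the derivative, and proving monotonicity up to quadratic errors, are ideas of \cite{BG24}.

The second is the spacetime positive mass theorem, which is known for smooth initial data in all dimensions \cite{SY,Witten,EHLS,HKLZ}. The low regularity versions known to us assume that the metric has a weak derivative; see \cite{Shibuya}, which follows Lee and LeFloch \cite{LL}. Timelike Ricci bounds, and hence the strong energy condition, have a derivative-free formulation by optimal transport \cite{McCann,MS} with its own stability theory \cite{CM}. So the main content of Theorem \ref{thm-closure} lies in the dominant and weak cases, for which we know of no such formulation.

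The third is the study of high frequency limits, which goes back to Isaacson \cite{Isaacson} and Burnett \cite{Burnett}. The closest result to Theorem \ref{thm-radiation} is that of Green and Wald \cite{GW}. For metrics with the weak energy condition and uniformly bounded first derivatives, under further convergence assumptions, they showed that backreaction is trace-free and satisfies the weak energy condition. Burnett's full conjecture has been proved under symmetry or gauge conditions together with derivative bounds \cite{HL1,GT,HL2,LR}. In all of these works some bound on first derivatives is a hypothesis. Our main observation is that such a bound, in $L^2$ and in suitable coordinates, is a consequence of the energy condition.

\subsection{Sketch of Proof}
Let $g=\eta+h$ be smooth and satisfy an energy condition, where $\eta$ is the Minkowski metric and $\|h\|_{C^\alpha}\le\eps$. We first change coordinates by solving an elliptic system in spacetime. The time function solves a $p$-d'Alembert equation with $p=0$. That these equations are elliptic for $p<1$ is an idea we take from \cite{BGMOS}. In the new coordinates we prove the interior estimate
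\begin{equation}\label{eq-main}
\int|\bd h|^2+|G(g)|\le C\eps.
\end{equation}
Let $L$ be the linearized Einstein operator. Up to errors, $Lh=G+q(\bd h)$ with $q$ quadratic. On transverse traceless waves $q$ is Isaacson's stress-energy tensor, which satisfies every energy condition. The rest of $h$ is controlled in $H^1$ by the $H^{-1}$ norm of $Lh$. The square of this norm is at most $C\eps$ times the left side of \eqref{eq-main}, up to lower order terms, because $\Delta^{-1}Lh$ is bounded by $C\eps$. Thus a suitable component of $Lh$ dominates the integrand in \eqref{eq-main} on average, while its average is $O(\eps)$ by integration by parts. This is a quantitative form of compensated compactness \cite{Tartar,Murat}.

At small scales the estimate gives Theorems \ref{thm-closure} and \ref{thm-radiation}. At large scales it shows that $E_r$ is almost monotone. For positivity we need estimates on individual slices. In our coordinates the Raychaudhuri equation becomes an elliptic equation in spacetime for the lapse, and this yields Morrey bounds for the data on each slice in a large annulus. We continue these slices inward with no control at all, cut them off to flat data outside the annulus, and apply Witten's argument. Averaging over the slices gives $E\ge|P|$.

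\subsection{Organization}
Section \ref{sec-prelim} contains the definitions. The coordinates are constructed in Section \ref{sec-gauge}, and the main estimate is proved in Section \ref{sec-energy}. Section \ref{sec-closure} deduces Theorems \ref{thm-closure} and \ref{thm-radiation}. Sections \ref{sec-monotone}--\ref{sec-positive} prove Theorem \ref{thm-pmt}: they treat monotonicity, the slices, and positivity, in that order. Two appendices contain the curvature computations.

\section{Preliminaries}\label{sec-prelim}

We write $z=(t,x)$ for points of $\R^{1+n}$. The indices $a,b$ run from $0$ to $n$, and $i,j,l$ from $1$ to $n$. Norms, balls, and $\Delta$ are Euclidean unless marked otherwise. We put $X\odot Y=X\otimes Y+Y\otimes X$ and $B\cdot T=B^{ab}T_{ab}$. Constants $c,C>0$ may depend on $n$, $\alpha$, and fixed auxiliary choices, but never on derivatives of the metric.

\subsection{Energy Conditions}
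A symmetric $2$-tensor $T$ on Minkowski space satisfies
\begin{itemize}
\item[(i)] the \emph{weak} energy condition if $T(X,X)\ge0$ for all timelike $X$;
\item[(ii)] the \emph{dominant} energy condition if $T(X,Y)\ge0$ for all future timelike $X,Y$;
\item[(iii)] the \emph{strong} energy condition if $T-\frac1{n-1}(\tr_\eta T)\eta$ satisfies the weak one.
\end{itemize}
On a Lorentzian manifold these conditions are read in orthonormal frames. Let $\cC$ be the set of tensors satisfying one fixed condition, and let $\cR$ be the set of finite sums of tensors $\zeta\otimes\zeta$ with $\zeta$ null. Both are closed, convex, Lorentz invariant cones. We have $\cR\subset\cC$, and $\cC$ contains no line.

Call a symmetric contravariant tensor $B$ \emph{positive} if $B\cdot T>0$ for all non-zero $T\in\cC$. The positive tensors form a non-empty open convex cone. For the dominant energy condition, $X\odot Y$ is positive whenever $X$ and $Y$ are future timelike.

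If $|g-\eta|\le\eps$ and $T$ satisfies the condition with respect to $g$, then $\dist(T,\cC)\le C\eps|T|$. So if $B$ is positive, $\eps$ is small, and $G+\Lambda g$ satisfies the condition, then
\begin{equation}\label{eq-pointed}
B\cdot G\ge c|G|-C|\Lambda|.
\end{equation}

\subsection{The Linearized Einstein Operator}
In coordinates, $G$ has the form $A(g)\bd^2g+A_1(g)(\bd g,\bd g)$. Moving one derivative in $(A(g)-A(\eta))\bd^2g$ gives, for $g=\eta+h$ with $h$ small,
\begin{equation}\label{eq-expansion}
G=Lh-q(\bd h)+\bd_aF^a+f,\qquad|F|\le C|h||\bd h|,\quad|f|\le C|h||\bd h|^2.
\end{equation}
Here $q$ is a tensor valued quadratic form with constant coefficients. The operator $L$ is formally self-adjoint when indices are raised with $\eta$. It annihilates Lie derivatives of $\eta$, and $L\psi$ is divergence free for every $\psi$. Its constraint components are
\begin{equation}\label{eq-linear-constraints}
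2(Lh)_{00}=\bd_i\bd_jh_{ij}-\bd_j\bd_jh_{ii},\qquad(Lh)_{0i}=\bd_jk^0_{ij}-\bd_ik^0_{jj},
\end{equation}
where $k^0_{ij}=\frac12(\bd_th_{ij}-\bd_ih_{0j}-\bd_jh_{0i})$. For continuous $h$ and a test tensor $\psi$ we write $\la Lh,\psi\ra=\int h\cdot L\psi$. The next lemma shows that this pairing is insensitive to coordinate changes.

\begin{lemma}\label{lem-change}
Suppose $\eta+h=\Phi^*(\eta+\tilde h)$, where $|h|$, $|\tilde h|$, and $\|\Phi-\operatorname{id}\|_{C^1}$ are $O(\eps)$. If $\psi$ is a fixed smooth, compactly supported, divergence free symmetric tensor, then $\int\psi\cdot h=\int\psi\cdot\tilde h+O(\eps^2)$. The same holds with the Euclidean metric in place of $\eta$.
\end{lemma}

\begin{proof}
With $\xi=\Phi-\operatorname{id}$ we have $h=\tilde h\circ\Phi+\mathcal L_\xi\eta+O(\eps^2)$. The Lie derivative pairs to zero with $\psi$. After a change of variables, the first term is paired with $|\det D\Phi^{-1}|\,\psi\circ\Phi^{-1}=\psi+O(\eps)$.
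\end{proof}

\subsection{The Energy and Momentum}
Let $\Sigma^n$ be a connected manifold without boundary that is the union of a compact set and an end $\{x\in\R^n:|x|>1\}$. Fix $0<\theta<1$. Let $M$ be an open neighborhood of $\{0\}\times\Sigma$ in $\R\times\Sigma$ that contains
\[
M_\infty=\{|x|>1,\ |t|<\theta|x|\}.
\]
We call $M$ spin if $\Sigma$ is spin.

\begin{defn}\label{def-af}
A continuous Lorentzian metric $g$ on $M$ is \emph{asymptotically flat} if $\{0\}\times\Sigma$ is spacelike and $h=g-\eta$ satisfies
\[
\|h(r\,\cdot)\|_{C^\alpha(M_\infty\cap\{|x|<2\})}=O(r^{-\tau})\quad\text{as }r\to\infty,
\]
for some $\tau>\frac{n-2}2$.
\end{defn}

\begin{defn}\label{def-approx}
Such a metric satisfies the \emph{dominant energy condition in the sense of approximations} if, on every open $U\Subset M$, there are smooth Lorentzian metrics $g_m$ whose Einstein tensors satisfy the dominant energy condition and which converge to $g$ in $C^0_{\rm loc}(U)$ and in $C^\alpha_{\rm loc}(U\cap M_\infty)$.
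\end{defn}

Put $\theta_1=\theta/100$. Choose a non-negative $\chi\in C_c^\infty((-\theta_1,\theta_1))$ with integral one that is positive on $[-\theta_1/2,\theta_1/2]$. Choose a smooth radial function $0\le\varphi\le1$ on $\R^n$ that equals one for $|x|\le4$ and is supported in $\{|x|<5\}$. Write $\varphi_r(x)=\varphi(x/r)$, and let $\omega_{n-1}=|S^{n-1}|$.

\begin{defn}\label{def-mass}
For a constant vector $X$, define $E_r\in\R$ and $P_r\in\R^n$ by
\[
p_r(X)=E_rX^0+P_{r,i}X^i=\frac1{2(n-1)\omega_{n-1}}\int h\cdot L\Big(\frac1r\chi\Big(\frac tr\Big)\varphi_r\,X\odot\bd_t\Big)\,dz.
\]
\end{defn}

The tensor $\chi(t/r)X\odot\bd_t$ is a Lie derivative of $\eta$. So the integrand is supported in $\{4r\le|x|\le5r,\ |t|\le\theta_1r\}\subset M_\infty$, and it involves no derivatives of $g$.

\begin{rem}
If $h$ is $C^1$, then \eqref{eq-linear-constraints} shows that $(E_r,P_r)$ is an average of ADM integrals over coordinate spheres. Suppose further that $g$ is smooth, satisfies the dominant energy condition, and has $\bd^sh=O(|x|^{-\tau-s})$ on $M_\infty$ for $s\le2$. For future timelike $X$, the divergence free field $Lh(X,\cdot)$ then has non-negative flux through spacelike annuli, up to $O(r^{n-2-2\tau})$. Up to this error, each integral in the average lies between those over the spheres of radii $r$ and $10r$ in $\{t=0\}$. Hence $(E,P)$ is the ADM energy-momentum of $\{t=0\}$.
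\end{rem}

\section{The Elliptic Gauge}\label{sec-gauge}

Let $g$ be a metric close to $\eta$ on a domain in $\R^{1+n}$. The slices $\{t=\text{const}\}$ have lapse $N=(-g^{00})^{-1/2}$ and future unit normal $\nu=-N\nabla t$. The tensor $\hat g^{-1}=g^{-1}+2\nu\otimes\nu$ is positive definite.

\begin{defn}
We say that $g$ is \emph{in elliptic gauge} if every coordinate function $z^b$ satisfies
\begin{equation}\label{eq-gauge}
\div_g(N^2\hat g^{-1}dz^b)=0.
\end{equation}
\end{defn}

For $b=0$ this reads $\div_g(N\nu)=0$. The condition is preserved by affine changes of coordinates that replace $dt$ by a positive multiple, since these fix $\nu$ and $\hat g$ and multiply $N$ by a constant.

\begin{prop}\label{prop-gauge}
Let $V$ be a bounded domain with smooth boundary. Let $g=\eta+h$ be smooth on $\overline V$ with $\|h\|_{C^\alpha}\le\eps$, where $\eps$ is small. There is a smooth diffeomorphism $\Phi$ of $V$ with $\|\Phi-\operatorname{id}\|_{C^{1,\alpha}}\le C\eps$ such that $\Phi_*g$ is in elliptic gauge. In particular, $\|\Phi_*g-\eta\|_{C^\alpha}\le C\eps$.
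\end{prop}

\begin{proof}
We look for the new time function in the form $s=t+v$ with $v=0$ on $\bd V$. The field $N\nu$ of its level sets is $\nabla s/g(\nabla s,\nabla s)$. Expanding at $h=0$ and $dv=0$ gives
\[
\sqrt{-\det g}\,\frac{g^{ab}\bd_bs}{g^{-1}(ds,ds)}=\delta^a_0-\bd_av+A^a(h,\bd v),
\]
where $A$ is smooth and $A(h,p)=O(|h|+|p|^2)$. We must therefore solve $\Delta v=\bd_aA^a(h,\bd v)$. The Dirichlet problem $\Delta v=\bd_aA^a$ has a unique solution for $A\in C^\alpha$, with $\|v\|_{C^{1,\alpha}}\le C\|A\|_{C^\alpha}$ \cite[Theorems 8.33 and 8.34]{GTr}. The contraction mapping principle gives a solution with $\|v\|_{C^{1,\alpha}}\le C\eps$.

With $N$ and $\hat g$ now defined by $s$, solve $\div_g(N^2\hat g^{-1}dy^i)=0$ with $y^i=x^i$ on $\bd V$. This equation is linear, and its coefficients are $\delta^{ab}+O(\eps)$ in $C^\alpha$. Hence $\|y-x\|_{C^{1,\alpha}}\le C\eps$. The map $\Phi=(s,y)$ is smooth by elliptic regularity. Extended by the identity, it is a small Lipschitz perturbation of the identity of $\R^{1+n}$, so it is a diffeomorphism of $V$.
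\end{proof}

Expanding \eqref{eq-gauge} gives
\begin{equation}\label{eq-gauge-linear}
|\Gamma h|\le C|h||\bd h|,
\end{equation}
where $\Gamma$ is a first order operator with constant coefficients. Write $L(\zeta)$ and $\Gamma(\zeta)$ for the real symbols obtained by replacing $\bd$ with $\zeta$. For a symmetric matrix $w$ and $\zeta\ne0$, set
\[
D(\zeta,w)=|\zeta|^{-2}|L(\zeta)w|^2+|\Gamma(\zeta)w|^2.
\]
The following lemma is proved in Appendix \ref{app-linear}.

\begin{lemma}\label{lem-symbol}
Let $w$ be real. If $B$ is positive, then
\[
B\cdot q(\zeta\otimes w)\ge c|\zeta|^2|w|^2-CD(\zeta,w).
\]
Moreover, for each $\delta>0$ there is a constant $C_\delta$ such that
\[
\dist(q(\zeta\otimes w),\cR)\le\delta|\zeta|^2|w|^2+C_\delta D(\zeta,w).
\]
\end{lemma}

\section{The Energy Estimate}\label{sec-energy}

Fix a bounded domain $V$ and a non-negative $\phi\in C_c^\infty(V)$. Let $g=\eta+h$ be smooth on $V$ and in elliptic gauge, with $\|h\|_{C^\alpha}\le\eps$. Set
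\[
\cE=\int\phi\,(|\bd h|^2+|G|)\,dz.
\]
This is finite by smoothness, but we assume no bound for it. All of our results rest on the next theorem.

\begin{theorem}\label{thm-energy}
Let $B$ be a smooth field of positive tensors near the support of $\phi$. If $\eps$ is small and $G+\Lambda g$ satisfies the energy condition, then
\begin{equation}\label{eq-energy}
\la Lh,\phi B\ra\ge c\,\cE-C(\eps^2+|\Lambda|),
\end{equation}
and consequently $\cE\le C(\eps+|\Lambda|)$. Moreover, for every $\delta>0$,
\begin{equation}\label{eq-defect}
\dist\Big(\int\phi\,(Lh-G)\,dz,\ \cR\Big)\le\delta\cE+C_\delta(\eps\cE+\eps^2).
\end{equation}
The constants are uniform when $(\phi,B)$ ranges over a smooth compact family.
\end{theorem}

Since $\phi\ge0$, we have $|\bd\phi|^2\le2\|\bd^2\phi\|_\infty\phi$, so $\kappa=\sqrt\phi$ is Lipschitz. Put $w=\kappa h$, extended by zero, and
\[
\Err=\eps\cE+\eps\sqrt\cE+\eps^2.
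\]
Then
\begin{equation}\label{eq-w}
\|\bd w-\kappa\,\bd h\|_{L^2}\le C\eps,\qquad\|\bd w\|_{L^2}\le\sqrt\cE+C\eps.
\end{equation}
We first show that $w$ is close to a superposition of gravitational waves. Let $\hat w$ be its unitary Fourier transform.

\begin{prop}\label{prop-offshell}
We have $\int D(\zeta,\hat w(\zeta))\,d\zeta\le C\Err$.
\end{prop}

\begin{proof}
By \eqref{eq-gauge-linear} and \eqref{eq-w}, $\|\Gamma w\|_{L^2}^2\le C(\eps^2\cE+\eps^2)$. The other part of the integral equals $(Lw,\cK w)$. Here the bracket is the Euclidean $L^2$ pairing of matrices, extended to $H^{-1}\times H^1$, and $\cK=(-\Delta)^{-1}L$ is a matrix of second order Riesz transforms.

Let $h_1$ be the product of $h$ with a fixed cutoff in $V$ that equals one near the support of $\phi$. Put $v=\cK h_1$. The Schauder estimate for the Newtonian potential gives
\[
|v|\le C\|h_1\|_{C^\alpha}\le C\eps.
\]
We have $\cK w=\kappa v+[\cK,\kappa]h_1$. Calder\'on's commutator theorem \cite{Calderon} states that
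\[
\|\bd[\cK,\kappa]u\|_{L^2}\le C\|\bd\kappa\|_\infty\|u\|_{L^2}.
\]
Together with \eqref{eq-w} and the $L^2$ boundedness of $\cK$, this yields
\begin{equation}\label{eq-kv}
|(Lw,[\cK,\kappa]h_1)|\le C\Err,\qquad\|\bd(\kappa v)\|_{L^2}\le C(\sqrt\cE+\eps).
\end{equation}
Next write $L=c^{ab}\bd_a\bd_b$ with constant matrices $c^{ab}$. Integration by parts gives
\[
(Lw,\kappa v)-(Lh,\phi v)=(c^{ab}\bd_bh,\ \kappa v\,\bd_a\kappa)-(c^{ab}h\,\bd_b\kappa,\ \bd_a(\kappa v)),
\]
and both terms on the right are $O(\Err)$. Finally, by \eqref{eq-expansion},
\[
(Lh,\phi v)=(G+q(\bd h)-f,\ \phi v)+(F^a,\ \kappa\,\bd_a(\kappa v)+\kappa v\,\bd_a\kappa).
\]
The first term is at most $C\eps\cE$, because $|v|\le C\eps$. The second is at most $C\eps\sqrt\cE(\sqrt\cE+\eps)$ by \eqref{eq-kv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-energy}]
Multiply \eqref{eq-expansion} by $\phi$ and integrate. Using $|\bd\phi|\le C\kappa$, \eqref{eq-w}, and Plancherel's theorem, we obtain
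\begin{align*}
\int\phi\,(Lh-G)\,dz&=\int q(\bd w)\,dz+O(\Err)\\
&=\int\big[q(\zeta\otimes\operatorname{Re}\hat w)+q(\zeta\otimes\operatorname{Im}\hat w)\big]\,d\zeta+O(\Err).
\end{align*}
The distance to a convex cone is sublinear. So the second inequality of Lemma \ref{lem-symbol} and Proposition \ref{prop-offshell} give \eqref{eq-defect}, once we use $\eps\sqrt\cE\le s\cE+\eps^2/s$ with $s$ small.

Suppose that $B$ is constant. The first inequality of Lemma \ref{lem-symbol}, together with \eqref{eq-pointed} and \eqref{eq-w}, gives
\[
\la Lh,\phi B\ra\ge c\,\cE-C\Err-C|\Lambda|.
\]
For small $\eps$ the error is absorbed, and \eqref{eq-energy} follows. For variable $B$, cover its range by small simplices of positive tensors. Barycentric coordinates and a partition of unity give $\phi B=\sum\phi_sB_s$, with $B_s$ constant and positive, $\phi_s\ge0$ smooth, and $\sum\phi_s=\phi$. Now add the estimates for the $\phi_s$. The bound for $\cE$ follows because $\la Lh,\phi B\ra=\int h\cdot L(\phi B)\le C\eps$.
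\end{proof}

\begin{rem}
Suppose that $g$ is any $C^\alpha_{\rm loc}$ limit of smooth metrics satisfying one of the energy conditions. Apply Proposition \ref{prop-gauge} and Theorem \ref{thm-energy} on a small ball and pass to the limit. This gives $C^{1,\alpha}$ coordinates in which $g\in W^{1,2}_{\rm loc}$. In these coordinates $g$ lies in the class of Geroch and Traschen \cite{GeT}, so its curvature is defined as a distribution.
\end{rem}

\section{Closure of the Energy Conditions}\label{sec-closure}

We now apply the energy estimate at small scales. The first step removes the gauge condition. Fix a smooth $0\le\phi\le1$ that is supported in $B_{3/4}$ and equals one on $B_{1/2}$.

\begin{prop}\label{prop-local}
Let $g=\eta+h$ be smooth on $\overline B_1$ with $\|h\|_{C^\alpha}\le\eps$ small. If $G+\Lambda g$ satisfies the energy condition and $|\Lambda|\le\eps$, then for every $\delta>0$
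\[
\int_{B_{3/4}}|G|\le C\eps,\qquad\dist\Big(\int\phi\,(Lh-G),\ \cR\Big)\le\delta\eps+C_\delta\eps^2.
\]
\end{prop}

\begin{proof}
Let $\Phi_*g=\eta+\tilde h$ be the metric from Proposition \ref{prop-gauge}, with Einstein tensor $\tilde G$. Theorem \ref{thm-energy} gives $\int_{B_{7/8}}(|\bd\tilde h|^2+|\tilde G|)\le C\eps$, and then it gives the second estimate for $\tilde h$. Since $G=\Phi^*\tilde G$, the first estimate follows, and $\int\phi\,G=\int\phi\,\tilde G+O(\eps^2)$. Lemma \ref{lem-change} gives $\int\phi\,Lh=\int\phi\,L\tilde h+O(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-closure} and \ref{thm-radiation}]
Fix $p\in M$. After a quadratic change of coordinates, $p$ is the origin, $g(0)=\eta$, and $\bd g(0)=0$. For small $r$ and all large $m$, depending on $r$, the tensor $z\mapsto g_m(rz)-\eta$ has norm at most $C_0r^2$ in $C^\alpha(\overline B_1)$. The rescaled metric has Einstein tensor $r^2G(g_m)(rz)$ and cosmological constant $r^2\Lambda$. Apply Proposition \ref{prop-local} with $\eps=(C_0+|\Lambda|)r^2$ and divide by $r^2$. We get
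\begin{gather}
\int_{B_{3/4}}|G(g_m)|(rz)\,dz\le C,\label{eq-L1}\\
\dist\Big(\int\phi(z)\,\big[L(g_m-\eta)-G(g_m)\big](rz)\,dz,\ \cR\Big)\le C\delta+C_\delta r^2.\label{eq-scaled}
\end{gather}
The constants and the range of $r$ are locally uniform in $p$. By \eqref{eq-L1}, the sequence $G(g_m)$ is bounded in $L^1_{\rm loc}$. Any weak limit point $T$ satisfies $|T|(B_{r/2}(p))\le Cr^{n+1}$, so it is a locally bounded tensor field.

Let $p$ be a Lebesgue point of $T$. In \eqref{eq-scaled} let $m\to\infty$ along the subsequence, then $r\to0$, and then $\delta\to0$. Since $L(g-\eta)$ is continuous and equals $G(g)$ at $p$, we find
\[
G(g)(p)-T(p)\in\cR.
\]
This proves Theorem \ref{thm-radiation}.

The energy condition and \eqref{eq-L1} show that $\int\phi(z)[G(g_m)+\Lambda g_m](rz)\,dz$ lies within $Cr^2$ of $\cC$. Hence $T(p)+\Lambda g(p)\in\cC$. Since $\cR\subset\cC$, the tensor $G(g)+\Lambda g$ satisfies the energy condition almost everywhere, and so everywhere by continuity.
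\end{proof}

Corollary \ref{cor-vacuum} is the case $T=0$, again extended to every point by continuity.

\section{Monotonicity}\label{sec-monotone}

From now on, $g$ is asymptotically flat and satisfies the dominant energy condition in the sense of approximations. In this section we show that $E_r$ and $P_r$ converge. Fix a domain $V$ with smooth boundary such that
\[
\{1\le|x|\le320,\ |t|\le64\theta_1\}\subset V\Subset\{|x|>\tfrac12,\ |t|<\theta|x|\},
\]
and put $W=\{2\le|x|\le7,\ |t|\le2\theta_1\}$.

For each large $r$, choose approximating metrics $g_m$ on a neighborhood of $r\overline V$ and of the compact part of $\{0\}\times\Sigma$ bounded by $\{|x|=7r\}$. For large $m$, Proposition \ref{prop-gauge} applies to $z\mapsto g_m(rz)$ on $V$. It produces a metric $\eta+h_{m,r}$ in elliptic gauge with
\[
\|h_{m,r}\|_{C^\alpha(V)}\le\eps:=Cr^{-\tau}.
\]
Define
\[
\cE(r)=r^{n-2}\limsup_{m\to\infty}\int_W\big(|\bd h_{m,r}|^2+|G(\eta+h_{m,r})|\big)\,dz.
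\]

\begin{theorem}\label{thm-monotone}
Let $X$ be a constant future timelike vector. For large $r$ and $4\le\lambda\le64$,
\[
p_{\lambda r}(X)-p_{r/4}(X)\ge c\,\cE(r)-Cr^{n-2-2\tau}.
\]
\end{theorem}

\begin{proof}
Let $h$ denote $z\mapsto g_m(rz)-\eta$ on $\overline V$, extended continuously to $\R^{1+n}$. Let $\Theta$ be the primitive of $\chi$ that vanishes at $-\infty$, and let $\nabla$ be the gradient of $\eta$. For $s\in\{\frac14,\lambda\}$, scaling gives
\[
p_{sr}(X;g_m)=\frac{r^{n-2}}{2(n-1)\omega_{n-1}}\big\la Lh,\,-\varphi_s\,X\odot\nabla\Theta(t/s)\big\ra.
\]
Choose a smooth function $\frac14\le\ell(x)\le\lambda$ with $|\bd\ell|\le100$ that equals $\frac14$ for $|x|\le\frac54$ and $\lambda$ for $|x|\ge2$. Put $u=\Theta(t/\ell(x))$. On the support of $\varphi_{1/4}$ we have $u=\Theta(4t)$. On the support of $d\varphi_\lambda$ we have $u=\Theta(t/\lambda)$, so
\[
\varphi_\lambda\,X\odot\nabla\big(\Theta(t/\lambda)-u\big)=X\odot\nabla\big(\varphi_\lambda(\Theta(t/\lambda)-u)\big).
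\]
This is a compactly supported Lie derivative of $\eta$, and it pairs to zero with $Lh$. Therefore $p_{\lambda r}-p_{r/4}$ is a fixed positive multiple of $r^{n-2}\la Lh,\phi B\ra$, where
\[
\phi=(\varphi_\lambda-\varphi_{1/4})\,\chi(t/\ell),\qquad B=-X\odot\nabla(t/\ell).
\]
The function $\phi$ is non-negative, supported in $V$, and bounded below on $W$. On its support $|t/\ell||\bd\ell|\le\theta<1$, so $-\nabla(t/\ell)$ is future timelike and $B$ is positive. By Lemma \ref{lem-change}, we may replace $h$ by $h_{m,r}$ at the cost of $O(\eps^2)$. Now apply \eqref{eq-energy} and let $m\to\infty$.
\end{proof}

\begin{corollary}\label{cor-limit}
The limit $E$ exists in $(-\infty,\infty]$. If it is finite, then $P$ exists and $\cE(r)\to0$. The limits do not depend on $\chi$ and $\varphi$.
\end{corollary}

\begin{proof}
Every number that is at least $16$ is a product of numbers in $[16,256]$. Since $n-2-2\tau<0$, summing Theorem \ref{thm-monotone} gives
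\[
p_R(X)\ge p_r(X)-Cr^{n-2-2\tau}\qquad\text{for }R\ge16r.
\]
So $p_r(X)$ converges in $(-\infty,\infty]$ for every future timelike $X$. Suppose that $E<\infty$. The limits for $X=\bd_t\pm\frac12\bd_i$ add up to $2E$, so both are finite and $P$ exists. Theorem \ref{thm-monotone} then gives $\cE(r)\to0$.

Let $(\tilde\chi,\tilde\varphi)$ be another choice of cutoffs, with primitive $\tilde\Theta$. Then
\[
\varphi\nabla\Theta-\tilde\varphi\nabla\tilde\Theta=\nabla\big(\tilde\varphi(\Theta-\tilde\Theta)\big)+(\varphi-\tilde\varphi)\nabla\Theta-(\Theta-\tilde\Theta)\nabla\tilde\varphi.
\]
So the two versions of $p_r(X)$ differ by $r^{n-2}\la Lh,\psi\ra$, with $h$ as in the previous proof and $\psi$ a fixed tensor supported in the interior of $W$. By Lemma \ref{lem-change} and \eqref{eq-expansion}, the difference for $g$ is at most $C\cE(r)+Cr^{n-2-2\tau}$. Thus if $E$ is finite for one choice, then all choices give the same $(E,P)$.
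\end{proof}

\section{Estimates on Slices}\label{sec-slices}

In this section $r$ and $m$ are fixed, and we write $g=\eta+h$ for $\eta+h_{m,r}$. This is a smooth metric on $V$ in elliptic gauge that satisfies the dominant energy condition, with $\|h\|_{C^\alpha}\le\eps$.

Let $\gamma$, $k$, and $H=\tr_\gamma k$ be the metric, second fundamental form, and mean curvature of the slices $\{t=\text{const}\}$. With $\mu=G(\nu,\nu)$ and $J=G(\nu,\cdot)$, the constraint equations are
\begin{equation}\label{eq-constraints}
2\mu=R_\gamma+H^2-|k|_\gamma^2,\qquad J=\div_\gamma k-dH.
\end{equation}
The energy condition gives $\mu\ge|J|_\gamma$ and $|G|\le C\mu$.

On each slice with $|t|\le2\theta_1$, let $y$ be the $\gamma$-harmonic functions on $\{2<|x|<7\}$ with boundary values $x$. As in Proposition \ref{prop-gauge}, they are coordinates and $\|y-x\|_{C^{1,\alpha}}\le C\eps$. In these coordinates write $\gamma=\delta+\sigma$, so that $\|\sigma\|_{C^\alpha}\le C\eps$. Set
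\[
\beta=|\bd\sigma|+|k|+\eps,\qquad\an=\{3\le|y|\le6\}.
\]
We use $B'_\rho$ for balls in $\R^n$. Our aim is the following estimate, which holds on every slice.

\begin{theorem}\label{thm-slices}
If $\eps$ is small and $|t|\le\theta_1$, then for every ball $B'_\rho$
\begin{equation}\label{eq-slice-morrey}
\int_{B'_\rho\cap\an}(\beta^2+\mu)\,dy\le C\eps\rho^{n-2+\alpha}.
\end{equation}
Moreover,
\begin{equation}\label{eq-slice-energy}
\int_{\an}(\beta^2+\mu)\,dy\le C\eps^2+C\int_{\{2<|x|<7\}}(|\bd h|^2+|G|)(t,x)\,dx.
\end{equation}
\end{theorem}

Put $Q=|k|^2+\mu$. We begin with a bound on spacetime balls.

\begin{prop}\label{prop-morrey}
If $B_{4\rho}(z)\subset V$, then $\int_{B_\rho(z)}Q\le C\eps\rho^{n-1+\alpha}$.
\end{prop}

\begin{proof}
There is a linear change of coordinates near the identity that takes $g(z)$ to $\eta$ and replaces $t$ by a multiple of $t$. It preserves the gauge. After dilating by $1/\rho$, the metric is within $C\eps\rho^\alpha$ of $\eta$ in $C^\alpha(B_3)$. Apply Theorem \ref{thm-energy} and note that $Q\le C(|\bd h|^2+|G|)$.
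\end{proof}

Next we use the equation for the time function to bound the mean curvature on a single slice.

\begin{prop}\label{prop-H}
Let $z=(t,x)$ and $B_{20\rho}(z)\subset V$. Then
\[
\int_{\{t\}\times B'_\rho(x)}H^2\le C\eps^2\rho^{n-2+2\alpha}+C\eps S,\qquad\text{where }S=\sup_{|t'-t|\le5\rho}\int_{\{t'\}\times B'_{5\rho}(x)}Q.
\]
\end{prop}

\begin{proof}
Let $v=\log N$. The gauge condition $\div_g(N\nu)=0$ says that $H=-\nu(v)$. Hence $\hat g^{-1}dv=\nabla^\gamma v-H\nu$. The Raychaudhuri equation
\[
\nu(H)=N^{-1}\Delta_\gamma N-|k|_\gamma^2-\Ric(\nu,\nu)
\]
therefore becomes
\[
\div_g(\hat g^{-1}dv)=N^{-1}\Delta_\gamma N-\nu(H)-H^2=|k|_\gamma^2-H^2+\Ric(\nu,\nu).
\]
This is a uniformly elliptic equation in spacetime, in divergence form and with $C^\alpha$ coefficients. Its right side is bounded in absolute value by $CQ$.

The Dirichlet Green's function $\mathcal G$ of such an operator on the ball $B_{2\rho}(z)\subset\R^{1+n}$ satisfies
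\[
|\mathcal G(z',z'')|\le C|z'-z''|^{1-n},\qquad|\bd_{z'}\mathcal G(z',z'')|\le C|z'-z''|^{-n};
\]
see \cite[Theorems 1.1 and 3.3]{GrW}. Write $v=v_1+v_2$, where $v_1$ is the Green potential of the right side. Proposition \ref{prop-morrey} gives $|v_1|\le C\eps\rho^\alpha$. So $v_2$ solves the homogeneous equation and has oscillation at most $C\eps\rho^\alpha$. The interior Schauder estimate gives $|\bd v_2|\le C\eps\rho^{\alpha-1}$ on $B_\rho(z)$.

For $z'\in B_\rho(z)$ we have
\[
|\bd v_1|(z')\le C\sum_sA_s(z'),\qquad A_s(z')=s^{-n}\int_{B_s(z')}Q,
\]
where $s$ runs over $4\rho,2\rho,\rho,\dots$. Proposition \ref{prop-morrey} gives $A_s\le C\eps s^{\alpha-1}$. Fubini's theorem shows that the integral of $A_s$ over $\{t\}\times B'_\rho(x)$ is at most $CsS$. Thus the $L^2$ norm of $A_s$ on this disc is at most $C(\eps s^\alpha S)^{1/2}$. Sum over $s$ and use $|H|\le C|\bd v|$.
\end{proof}

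\begin{proof}[Proof of Theorem \ref{thm-slices}]
Call $(z,\rho)$ admissible if $B_{100\rho}(z)\subset W$. Define
\[
\mathcal M=\sup\ \rho^{2-n-\alpha}\int_{\{t\}\times B'_\rho(x)}(Q+|\bd\sigma|^2),
\]
where the supremum is over admissible pairs. It is finite by smoothness.

Fix an admissible pair. An affine change of the harmonic coordinates makes $\gamma$ Euclidean at $z$, and then $|\gamma-\delta|\le C\eps\rho^\alpha$ on $B'_{4\rho}(x)$. We have $R_\gamma=2\mu+|k|_\gamma^2-H^2$ by \eqref{eq-constraints}. Proposition \ref{prop-harmonic} of Appendix \ref{app-harmonic}, after scaling, gives
\[
\int_{\{t\}\times B'_\rho(x)}(Q+|\bd\sigma|^2)\le C\eps\rho^{n-2+\alpha}+C\int_{\{t\}\times B'_{4\rho}(x)}H^2.
\]
Apply Proposition \ref{prop-H} with radius $4\rho$. Each disc that occurs in $S$ is covered by a bounded number of admissible discs of radius $\rho/2$, so $S\le C\mathcal M\rho^{n-2+\alpha}$. Hence $\mathcal M\le C\eps+C\eps\mathcal M$, and $\mathcal M\le C\eps$. This proves \eqref{eq-slice-morrey} for small balls, and a covering gives the general case.

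For \eqref{eq-slice-energy}, note that $|k|\le C|\bd h|$ and $\mu\le C|G|$. In the coordinates $x$ we have $|\gamma^{ij}\bd_i\bd_j(y-x)|\le C|\bd h|$. The interior $W^{2,2}$ estimate bounds $\|\bd^2y\|_{L^2(\an)}$, and hence $\|\bd\sigma\|_{L^2(\an)}$, by $C\eps$ plus a multiple of the $L^2$ norm of $\bd h$ on $\{t\}\times\{2<|x|<7\}$.
\end{proof}

\section{Positivity of the Mass}\label{sec-positive}

It remains to prove $E\ge|P|$. We first give a version of Witten's argument that needs estimates only in a collar of the boundary.

Let $(\Omega,\gamma,k)$ be a smooth, compact, connected, spin initial data set with $\mu\ge|J|_\gamma$. Suppose that a collar of $\bd\Omega$ is identified with $\an$, with $\bd\Omega=\{|y|=6\}$. Suppose that on this collar $\gamma=\delta+\sigma$, $|\sigma|\le C\eps$, and \eqref{eq-slice-morrey} holds. Define
\begin{equation}\label{eq-slice-charges}
E'=\frac12\int_{\an}\sigma_{ij}(\bd_i\bd_j\varphi-\delta_{ij}\Delta\varphi)\,dy,\qquad P_i'=-\int_{\an}(k_{ij}-k_{ll}\delta_{ij})\,\bd_j\varphi\,dy,
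\end{equation}
and put $\cE'=\int_{\an}(\beta^2+\mu)\,dy$.

\begin{prop}\label{prop-witten}
If $\eps$ is small, then $E'-|P'|\ge-C\cE'$. The constant does not depend on the data outside the collar.
\end{prop}

\begin{proof}
\textbf{Step 1.} We cut off the data. On $\an$ put $\gamma'=\delta+\varphi\sigma$ and $k'=\varphi k$. Keep the original data inside, where we set $\varphi=1$, and attach a Euclidean end with $k'=0$. Call the resulting manifold $\Sigma'$, and define $(\mu',J')$ by \eqref{eq-constraints}. Let
\[
\Pi(\sigma,k)=\big(\tfrac12(\bd_i\bd_j\sigma_{ij}-\bd_j\bd_j\sigma_{ii}),\ \bd_jk_{ij}-\bd_ik_{jj}\big)
\]
be the linearized constraint operator, and let $Z=\varphi\Pi(\sigma,k)-\Pi(\varphi\sigma,\varphi k)$. Then $Z$ is supported in $\{4\le|y|\le5\}$, $|Z|\le C\beta$, and $\int Z\,dy=(E',P')$.

Expand both sets of constraints as in \eqref{eq-expansion} and subtract. The difference $(\mu',J')-\varphi\,(\mu,J)$ is also supported in $\{4\le|y|\le5\}$. After multiplying by a cutoff that equals one there, we get
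\begin{equation}\label{eq-glued}
(\mu',J')=\varphi\,(\mu,J)-Z+\bd_iF^i+f,\qquad|F|\le C\eps\beta,\quad|f|\le C\beta^2,
\end{equation}
with $F$ and $f$ supported in the interior of $\an$.

Adams' trace inequality \cite[Theorem 7.2.2]{AH} says that $H^1$ embeds in $L^p(d\varsigma)$, with $p=\frac{2(n-2+\alpha)}{n-2}>2$, for any measure $\varsigma$ with $\varsigma(B'_\rho)\le\rho^{n-2+\alpha}$ for all balls. By \eqref{eq-slice-morrey} and H\"older's inequality, it follows that
\begin{equation}\label{eq-form}
\int_{\an}(\beta^2+\mu)\,u^2\,dy\le C\eps\|u\|^2_{H^1(\an)}.
\end{equation}

\textbf{Step 2.} We estimate the curvature term in Witten's formula. Take the spacetime spinor bundle of $\Sigma'$. It has a parallel Hermitian involution $e_0$ that anticommutes with Clifford multiplication. Put
\[
\tilde\nabla_i=\nabla_i+\tfrac12k'_{ij}e_je_0,\qquad\cD=e_i\tilde\nabla_i.
\]
The operator $\cD$ is formally self-adjoint. If $\Psi$ is smooth and constant near infinity, then \cite{Witten,PT}
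\begin{equation}\label{eq-witten}
\int|\cD\Psi|^2=\int|\tilde\nabla\Psi|^2+\frac12I(\Psi),\qquad I(\Psi)=\int\big(\mu'|\Psi|^2+J'(\xi)\big)\,dv_{\gamma'}.
\end{equation}
Here $\xi=\la e_ie_0\Psi,\Psi\ra e_i$ satisfies $|\xi|_{\gamma'}\le|\Psi|^2$. There is no boundary term, since the end is flat.

Trivialize the bundle on $\{|y|\ge3\}$ by the frame $(\gamma')^{-1/2}\bd_i$. Then $\tilde\nabla-\bd$ is $O(\beta)$ on $\an$ and vanishes for $|y|\ge5$. Let $\Psi_0$ be a smooth spinor that is constant on $\{|y|\ge3\}$, and write $|\Psi_0|$ for its length there. Let $\Psi=\Psi_0+\Xi$ with $\Xi$ compactly supported, and put $\|\Xi\|=\|\Xi\|_{H^1(\an)}$. Hardy's inequality on $\{|y|\ge3\}$ and \eqref{eq-form} give
\[
\|\Xi\|\le C\|\bd\Xi\|_{L^2(|y|\ge3)}\le C\|\tilde\nabla\Psi\|_{L^2}+C\sqrt{\cE'}|\Psi_0|+C\sqrt\eps\|\Xi\|,
\]
and the last term can be absorbed.

On $\an$ let $Y=\sqrt{\det\gamma'}\,(|\Psi|^2,\xi)$. Let $Y_0=(|\Psi_0|^2,\xi_0)$ be the corresponding constant vector for $\Psi_0$ and the Euclidean metric. Then
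\[
|Y-Y_0|\le C(\eps|\Psi_0|^2+|\Psi_0||\Xi|+|\Xi|^2),\qquad|\bd Y|\le C(\beta|\Psi|^2+|\Psi||\bd\Xi|).
\]
Pair \eqref{eq-glued} with $Y$ and integrate the term $\bd_iF^i$ by parts. The first term of \eqref{eq-glued} contributes a non-negative integrand wherever $\gamma'=\gamma$, and one that is at least $-C\eps\mu|\Psi|^2$ on $\an$. Using \eqref{eq-form}, $\eps\le\beta$, and the Cauchy--Schwarz inequality, we find
\[
I(\Psi)\ge-Y_0\cdot(E',P')-C\big(\cE'|\Psi_0|^2+\sqrt{\cE'}|\Psi_0|\|\Xi\|+\sqrt\eps\|\Xi\|^2\big).
\]
Insert the bound for $\|\Xi\|$ and use \eqref{eq-witten}. For small $\eps$ this gives
\begin{equation}\label{eq-coercive}
\int|\cD\Psi|^2\ge\frac12\int|\tilde\nabla\Psi|^2-\frac12Y_0\cdot(E',P')-C\cE'|\Psi_0|^2.
\end{equation}

\textbf{Step 3.} We solve Witten's equation. Let $\mathcal H$ be the completion of the compactly supported spinors in the norm $\|\tilde\nabla\Xi\|_{L^2}$. This norm controls $\|\Xi\|$, and $\Sigma'$ is connected, so $\mathcal H$ embeds in $H^1_{\rm loc}$. By \eqref{eq-coercive} with $\Psi_0=0$, the map $\cD\colon\mathcal H\to L^2$ has closed range.

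A spinor $\Xi\in L^2$ orthogonal to the range is a smooth solution of $\cD\Xi=0$. For standard cutoffs $\kappa_R$ at radius $R\to\infty$ we have $\|\cD(\kappa_R\Xi)\|_{L^2}\to0$. Then $\kappa_R\Xi\to0$ in $\mathcal H$, so $\Xi=0$. Thus $\cD$ is onto, and we may choose $\Xi\in\mathcal H$ with $\cD(\Psi_0+\Xi)=0$. Inequality \eqref{eq-coercive} extends to this spinor by continuity, and for $|\Psi_0|=1$ it gives
\[
E'+\xi_0\cdot P'\ge-C\cE'.
\]
Any unit vector $v$ occurs as $\xi_0$, by taking $\Psi_0$ in the $+1$ eigenspace of $v^ie_ie_0$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pmt}]
By Corollary \ref{cor-limit}, we may assume that $E<\infty$, so that $P$ exists and $\cE(r)\to0$. Fix $r$ and then $m$ large, and use the notation of Section \ref{sec-slices}.

Consider a slice of the elliptic gauge with $|t|\le\theta_1$. In the original rescaled coordinates, it is the graph of a function $u$ over $\{\frac32\le|x|\le7\}$ with $|u|\le\theta_1+C\eps$ and $|\bd u|\le C\eps$. Multiply $u$ by a cutoff with gradient at most $2$ that vanishes near $\{|x|\le\frac32\}$ and equals one for $|x|\ge\frac52$. The new graph is still spacelike, and it continues inward as part of $\{0\}\times\Sigma$. We obtain a compact, connected, spin, spacelike hypersurface for $r^{-2}g_m$ that has $\an$ as a boundary collar. Its data satisfy $\mu\ge|J|$. By Theorem \ref{thm-slices}, Proposition \ref{prop-witten} applies, and
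\begin{equation}\label{eq-each-slice}
E'(t)-|P'(t)|\ge-C\eps^2-C\int_{\{2<|x|<7\}}(|\bd h|^2+|G|)(t,x)\,dx.
\end{equation}

We now rewrite \eqref{eq-slice-charges} in the coordinates $x$ of the elliptic gauge. The tensor $\bd_i\bd_j\varphi-\delta_{ij}\Delta\varphi$ is divergence free. By Lemma \ref{lem-change}, replacing $(\sigma,y)$ with $(h_{ij},x)$ changes $E'$ by $O(\eps^2)$. Next, $k=k^0+O(\eps|\bd h|)$ and $\|y-x\|_{C^1}\le C\eps$. So replacing $(k,y)$ with $(k^0,x)$ changes $P'$ by at most $C\eps\int|\bd h|\,dx$. Both errors are absorbed in the right side of \eqref{eq-each-slice}.

Multiply by $\chi(t)$ and integrate. By \eqref{eq-linear-constraints}, the averaged integrals are $(n-1)\omega_{n-1}$ times the quantities of Definition \ref{def-mass} for $h_{m,r}$ at radius one. By Lemma \ref{lem-change}, they differ from those of the rescaled metric $g_m$ by $O(\eps^2)$. Use the triangle inequality for $P'$, scale back, and let $m\to\infty$. This gives
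\[
E_r-|P_r|\ge-C\cE(r)-Cr^{n-2-2\tau}.
\]
The right side tends to zero as $r\to\infty$, so $E\ge|P|$.
\end{proof}

\appendix

\section{The Linearization of the Einstein Tensor}\label{app-linear}

Here we prove Lemma \ref{lem-symbol}. To first order in $h$,
\[
\sqrt{-\det g}=1+\tfrac12\tr_\eta h,\qquad N^2\hat g^{a0}=(1,-h_{0i}),\qquad N^2\hat g^{ij}=\delta_{ij}-h_{ij}-h_{00}\delta_{ij}.
\]
So the symbol of the linearization of \eqref{eq-gauge} is
\begin{align*}
\Gamma_0(\zeta)w&=\tfrac12\zeta_0\tr_\eta w-\zeta_iw_{0i},\\
\Gamma_i(\zeta)w&=\zeta_i(\tfrac12\tr_\eta w-w_{00})-\zeta_0w_{0i}-\zeta_jw_{ij}.
\end{align*}
Call $w$ \emph{transverse traceless} if $w_{0a}=0$, $w_{ii}=0$, and $\zeta_jw_{ij}=0$. Such a $w$ lies in the kernel of $\Gamma(\zeta)$.

\begin{prop}\label{prop-kernel}
Suppose that $\zeta\ne0$, $w\ne0$, and $D(\zeta,w)=0$. Then $\zeta$ is null, $w$ is transverse traceless, and
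\[
q(\zeta\otimes w)=\tfrac14|w|^2\,\zeta\otimes\zeta.
\]
\end{prop}

\begin{proof}
The equation $L(\zeta)w=0$ is equivalent to the vanishing of the linearized Ricci tensor, that is, to
\[
\eta^{-1}(\zeta,\zeta)\,w=\zeta\odot d,\qquad d_b=\zeta^aw_{ab}-\tfrac12\zeta_b\tr_\eta w.
\]
If $\zeta$ is not null, then $w=\zeta\odot v$ for some covector $v$. If $\zeta$ is null, then $d=0$. In that case $\zeta_0\ne0$, so we can choose $v$ such that $w'=w-\zeta\odot v$ has $w'_{0a}=0$. Subtracting $\zeta\odot v$ does not change $d$, and $d=0$ then says that $w'$ is transverse traceless.

In both cases $\Gamma(\zeta)(\zeta\odot v)=0$. A direct computation gives $\Gamma_0(\zeta)(\zeta\odot v)=-|\zeta|^2v_0$, and, when $v_0=0$, it gives $\Gamma_i(\zeta)(\zeta\odot v)=-|\zeta|^2v_i$. So $v=0$, which proves the first two claims.

After rotating and scaling, $\zeta=du$ with $u=t-x^1$. Consider the plane wave $\eta+sw\cos u$ for small $s$. Let $\mathsf g(u)=I+sw\cos u$ be its block in the variables $x^2,\dots,x^n$. Its Einstein tensor is
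\[
G=-\Big(\tfrac12(\log\det\mathsf g)''+\tfrac14\tr\big((\mathsf g^{-1}\mathsf g')^2\big)\Big)\,du\otimes du.
\]
The mean over a period is $-\frac18s^2|w|^2\zeta\otimes\zeta+O(s^3)$. By \eqref{eq-expansion}, the mean is also $-\frac12s^2q(\zeta\otimes w)+O(s^3)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-symbol}]
By homogeneity we may work on the compact set $|\zeta|=|w|=1$. On the subset $\{D=0\}$, Proposition \ref{prop-kernel} shows that $q(\zeta\otimes w)$ is a non-zero element of $\cR\subset\cC$. Hence, on a neighborhood of this subset, $B\cdot q\ge c$ and $\dist(q,\cR)\le\delta$. Outside that neighborhood $D$ has a positive lower bound and $q$ is bounded. Both inequalities follow.
\end{proof}

\section{Scalar Curvature in Harmonic Coordinates}\label{app-harmonic}

This appendix proves the Riemannian estimate used in Section \ref{sec-slices}.

\begin{prop}\label{prop-harmonic}
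Let $\gamma=\delta+\sigma$ be a smooth metric on $B'_2$ for which the coordinates are harmonic. Assume that $|\sigma|\le\eps$ with $\eps$ small. If $R_\gamma=f_1-f_2$ with $f_1,f_2\ge0$, then
\[
\int_{B'_1}(f_1+|\bd\sigma|^2)\le C\eps+C\int_{B'_2}f_2.
\]
\end{prop}

\begin{proof}
Bochner's formula for the coordinate functions gives $R_\gamma=\frac12\gamma_{ij}\Delta_\gamma\gamma^{ij}-|\Gamma_\gamma|^2$, where $\Gamma_\gamma$ denotes the Christoffel symbols. Let $\ell=\log\det\gamma$. Up to $O(|\sigma||\bd\sigma|^2)$, we have
\[
\gamma_{ij}\Delta_\gamma\gamma^{ij}=-\Delta_\gamma\ell+|\bd\sigma|^2,\qquad|\Gamma_\gamma|^2=\tfrac34|\bd\sigma|^2-\tfrac12\bd_j\sigma_{il}\bd_l\sigma_{ij}.
\]
We also have the identity
\[
\bd_j\sigma_{il}\bd_l\sigma_{ij}=\sum_i(\bd_j\sigma_{ij})^2+\bd_j(\sigma_{il}\bd_l\sigma_{ij}-\sigma_{ij}\bd_l\sigma_{il}).
\]
The harmonic condition gives $\bd_j\sigma_{ij}=\frac12\bd_i\ell+O(|\sigma||\bd\sigma|)$. Since $-\frac12\Delta_\gamma\ell+\frac18|\nabla\ell|_\gamma^2=2e^{\ell/4}\Delta_\gamma e^{-\ell/4}$, these formulas combine to
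\[
e^{\ell/4}R_\gamma+\tfrac14|\bd\sigma|^2=2\Delta(e^{-\ell/4}-1)+\bd_iF^i+O(|\sigma||\bd\sigma|^2),\qquad|F|\le C|\sigma||\bd\sigma|.
\]
Multiply by $\kappa^2$, where $\kappa\in C_c^\infty(B'_2)$ equals one on $B'_1$, and integrate by parts. The right side contributes at most $C\eps+C\eps\int\kappa^2|\bd\sigma|^2$, and the last term is absorbed on the left.
\end{proof}

\end{document}
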